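\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hess}{Hess}

\numberwithin{equation}{section}

\title{A bound on the non-solvable part of pseudo-Euclidean crystallographic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a crystallographic group of isometries of $\R^{p,q}$ is virtually an extension of a polycyclic normal subgroup by a quotient of dimension at most $3p$, whatever $q$ is. In particular, closed complete flat manifolds of signature $(p,q)$ with $q>2p$ have zero simplicial volume. The proof rests on a sharp inequality between dimension and growth for discrete subgroups of $O(p,q)$, which we obtain by Fermion calculus.
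\end{abstract}

\section{Introduction}

This paper is devoted to the following theorem.

\begin{theorem}\label{main-intro}
Let $1\le p\le q$, and let $\Gamma$ be a finitely generated subgroup of $O(p,q)\ltimes\R^{p+q}$ acting properly discontinuously on $\R^{p+q}$. Then a subgroup $\Gamma'$ of finite index fits in an exact sequence
\[
1\longrightarrow K\longrightarrow\Gamma'\longrightarrow\Delta\longrightarrow 1,
\]
where $K$ is polycyclic and $\Delta$ has a classifying space of dimension at most $3p$. If $M=\Gamma\backslash\R^{p+q}$ is compact, then moreover:
\begin{itemize}
\item The Hirsch length of $K$ is at least $q-2p$;
\item If $q>2p$ and $\Gamma$ is torsion-free, the simplicial volume and all the $L^2$-Betti numbers of $M$ vanish.
\end{itemize}
\end{theorem}

Nothing is assumed about the Zariski closure of the linear part of $\Gamma$, and the bound $3p$ does not depend on $q$. Products of the free groups of Margulis \cite{Margulis} show that it cannot be lowered below $p$.

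Auslander's conjecture \cite{Auslander} predicts that $\Delta$ can be taken trivial when $M$ is compact. It is known for $p=1$ by Goldman--Kamishima \cite{GK} and for $p=2$ by Abels--Margulis--Soifer \cite{AMS05}; see \cite{FG,AMS20} for low dimensions and \cite{AMS02} for Zariski dense linear parts. For general $p$, the classical bound on the dimension of $\Delta$ is the dimension $pq$ of the symmetric space. The second item answers, for complete flat manifolds with $q>2p$, the question of whether closed affine manifolds have zero simplicial volume. Bucher--Connell--Lafont \cite{BCL} proved this vanishing in the aspherical case when the holonomy is injective and contains a non-trivial translation. We stress that Theorem \ref{main-intro} is a partial result on both problems. It does not prove Auslander's conjecture, and its two items give no information when $p\le q\le 2p$.

The proof compares the dimension of $\Delta$ with its growth. Kapovich \cite{Kapovich} proved that the homological dimension of a Kleinian group, relative to its cusps, is at most one plus its critical exponent. He used the natural maps of Besson--Courtois--Gallot \cite{BCG}. Connell--McReynolds--Wang \cite{CMW} replaced these maps by the gradient flow of a Patterson--Sullivan potential, and obtained vanishing theorems in nonpositive curvature from the partial traces of its Hessian. We use a potential of the same kind. Its partial traces are hard to control in higher rank, because of the flats, so we estimate its Morse index instead. The estimate comes from the rank of a matrix with entries in a Clifford algebra, and it leads to an inequality which is sharp in every rank (Theorem \ref{dimension}). The growth of $\Delta$ is then bounded by packing volumes in $\R^{p+q}$. For that step we select semigroups in the manner of Abels--Margulis--Soifer \cite{AMS95} and Quint \cite{Quint}. Entropy was used earlier, in a different way, as an obstruction to proper affine actions of surface groups by Labourie \cite{Labourie}.

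Section 2 fixes notation and constructs $\Delta$ as a discrete subgroup of $O(p,q)$. In section 3 we show that every torsion-free discrete subgroup of $O(p,q)$ has a classifying space of dimension at most
\[
p\,(1+2\delta),
\]
where $\delta$ is the growth exponent defined in \eqref{exponents}. In section 4 we show that properness forces $\delta\le 1$, and Theorem \ref{main-intro} follows.

\section{Preliminaries}

We collect here some facts about the symmetric space of $O(p,q)$ and about linear parts of discrete affine groups. Throughout, $n=p+q$. The space $\R^n$ carries its standard Euclidean norm, and $O(p,q)$ is the orthogonal group of $\eta=\mathrm{diag}(I_p,-I_q)$. For a matrix, $\|\cdot\|$ is the operator norm and $|\cdot|$ the Hilbert--Schmidt norm.

\subsection{Growth exponents}

Let $s_1(g)\ge\dots\ge s_n(g)$ be the singular values of $g\in GL_n(\R)$, and put
\[
J(g)=\prod_{i=1}^n\max(1,s_i(g)).
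\]
This is the operator norm of $g$ on the exterior algebra, so $J(gh)\le J(g)J(h)$. If $|\det g|=1$, then $J(g^{-1})=J(g)$.

We realize the symmetric space of $O(p,q)$ as $X=\{gg^T: g\in O(p,q)\}$, with base point $o=I_n$ and action $g\cdot x=gxg^T$. Its Riemannian geodesics through $o$ are the curves $t\mapsto e^{2tA}$, where
\begin{equation}\label{tangent}
A=\begin{pmatrix}0&a^T\\ a&0\end{pmatrix},\qquad a\in\R^{q\times p}.
\end{equation}
The formula $d(g\cdot o,h\cdot o)=\log J(g^{-1}h)$ defines a proper invariant distance on $X$. For a discrete subgroup $\Delta\subset O(p,q)$, let $N(x,R)$ be the number of $g\in\Delta$ with $d(x,g\cdot o)\le R$. The \emph{growth exponent} and the \emph{uniform growth exponent} are
\begin{equation}\label{exponents}
\delta(\Delta)=\limsup_{R\to\infty}\frac{\log N(o,R)}{R},\qquad
\delta_u(\Delta)=\limsup_{R\to\infty}\frac{\log\sup_{x\in X}N(x,R)}{R}.
\end{equation}
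A ball of radius $R$ containing an orbit point lies in the ball of radius $2R$ about that point. Hence $N(x,R)\le N(o,2R)$, and
\begin{equation}\label{twice}
\delta(\Delta)\le\delta_u(\Delta)\le 2\delta(\Delta).
\end{equation}

\subsection{A convex kernel}

As a smooth substitute for $d$ we use the invariant function
\[
b(x,y)=\frac12\log\det(x+y),\qquad x,y\in X.
\]
Since $\det(I+gg^T)=\prod_i(1+s_i(g)^2)$, we have $d\le b\le d+\frac n2\log 2$.

\begin{lemma}\label{kernel}
For every $y\in X$ there is $\sigma\in\R^{q\times p}$ with $\|\sigma\|<1$ such that, for $A$ as in \eqref{tangent}, the first and second derivatives of $t\mapsto b(e^{2tA},y)$ at $t=0$ are
\[
\ell_\sigma(a)=\tr(\sigma^Ta),\qquad h_\sigma(a)=|a|^2-\tr\big((\sigma^Ta)^2\big).
\]
The quadratic form $h_\sigma$ is positive definite. In particular, $b(\cdot,y)$ is convex.
\end{lemma}

\begin{proof}
Let $P=(I+y)^{-1}$ and $\Sigma=2P-I$. The matrix $\Sigma$ is symmetric and $\|\Sigma\|<1$. It anticommutes with $\eta$, because $\eta y\eta=y^{-1}$. So it has the form \eqref{tangent}, with some $\sigma$ in place of $a$. As $\tr A=0$, the first derivative is $\tr(PA)=\frac12\tr(\Sigma A)=\ell_\sigma(a)$. The second is
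\[
2\tr(PA^2)-2\tr(PAPA)=\frac12\big(\tr A^2-\tr(\Sigma A\Sigma A)\big)=h_\sigma(a).
\]
Finally, $\tr((\sigma^Ta)^2)\le|\sigma^Ta|^2\le\|\sigma\|^2|a|^2$.
\end{proof}

All derivatives of positive order of $b(\cdot,y)$ at $o$ are polynomials in $P$. By invariance, the covariant derivatives of each positive order are therefore bounded on $X$, uniformly in $y$.

\subsection{The linear part of a proper action}\label{linearpart}

Let $\Gamma$ be as in Theorem \ref{main-intro}, and write $L(\gamma)$ for the linear part of $\gamma$. We freely replace $\Gamma$ by subgroups of finite index. We may thus assume that the Zariski closure of $L(\Gamma)$ is Zariski connected, and that $L(\Gamma)$ lies in its identity component for the usual topology. Choose a Levi decomposition $H\ltimes U$ of this component, with $U$ unipotent and $H\subset O(p,q)$ connected reductive. Let
\[
\rho:\Gamma\to H
\]
be the composition of $L$ with the projection to $H$. Its image is Zariski dense in $H$.

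\begin{proposition}\label{structure}
After passing to a subgroup of finite index, there is a homomorphism $\rho':\Gamma\to O(p,q)$ such that:
\begin{enumerate}[\rm (a)]
\item The kernel $K$ is polycyclic, and the image $\Delta$ is discrete and torsion-free.
\item There is a compact set $Z\subset H$ such that every $g\in\Delta$ has a preimage $\gamma_g$ with $\rho(\gamma_g)\in gZ$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $H=GT$, where $G$ is connected semisimple, $T$ is the identity component of the center, and $G\cap T$ is finite. Write $T=T_c\times\exp\mathfrak t$, with $T_c$ compact and $\exp\mathfrak t$ split. The image of $\Gamma$ in $H/G=T/(G\cap T)$ is finitely generated and abelian, so we may assume that it is free abelian. It then lifts to $T$, and
\[
\rho(\gamma)=g(\gamma)\,t_c(\gamma)\exp t(\gamma)
\]
for homomorphisms $g$, $t_c$, $t$ with values in $G$, $T_c$, $\mathfrak t$.

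We use a theorem of Auslander \cite[Theorem 8.24]{Raghunathan}: if a discrete subgroup of a Lie group is projected modulo a closed connected solvable normal subgroup, then the closure of its image has solvable identity component. We apply it in $(H\ltimes U)\ltimes\R^n$, with the normal subgroup $TU\ltimes\R^n$. The Lie algebra of the closure of $g(\Gamma)$ is thus solvable. By Zariski density it is an ideal, so it is zero and $g(\Gamma)$ is discrete. By Selberg's lemma we may assume that $g(\Gamma)$ is torsion-free. The group $K=\ker g$ is discrete in the connected solvable Lie group $TU\ltimes\R^n$, hence polycyclic \cite[Chapter III]{Raghunathan}.

Let $\mathfrak t_0$ be the linear span of $t(K)$, and let $\mathrm{pr}:\mathfrak t\to\mathfrak t$ be a projection with kernel $\mathfrak t_0$. Put $\rho'(\gamma)=g(\gamma)\exp(\mathrm{pr}\,t(\gamma))$. Its kernel is $K$. Its image lies in $G\times\exp\mathfrak t$ and projects isomorphically onto $g(\Gamma)$, which proves (a). The quotient $\mathfrak t_0/t(K)$ is compact, which proves (b).
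\end{proof}

\begin{remark}\label{rescale}
Let $V_i\subset\R^n$ be the subspace annihilated by all products of $i$ elements of the Lie algebra of $U$. Choose an $H$-invariant complement of $V_{i-1}$ in $V_i$, and let $\phi_\tau$ act on it by the scalar $\tau^{-i}$. Then $\phi_\tau$ commutes with $H$, and $\phi_\tau L(\gamma)\phi_\tau^{-1}\to\rho(\gamma)$ as $\tau\to0$. Given a finite subset of $\Gamma$, we can therefore conjugate the action by a linear map so that
\[
\|L(\gamma)-\rho(\gamma)\|\le1
\]
on this subset, with $\rho$ unchanged. The conjugated action is still properly discontinuous and volume preserving.
\end{remark}

\section{Dimension and growth in $O(p,q)$}

In this section $\Delta$ is any torsion-free discrete subgroup of $O(p,q)$. We prove the following higher rank counterpart of the inequality in \cite{Kapovich}.

\begin{theorem}[Dimension and growth]\label{dimension}
The manifold $\Delta\backslash X$ has the homotopy type of a CW complex of dimension at most
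\[
p\,\big(1+\delta_u(\Delta)\big)\le p\,\big(1+2\delta(\Delta)\big).
\]
\end{theorem}

Fix $s>\delta_u(\Delta)$. We shall apply Morse theory to the $\Delta$-invariant function
\[
F(x)=-\frac1s\log\sum_{g\in\Delta}e^{-s\,b(x,g\cdot o)}.
\]
We begin with its behavior at infinity.

\begin{lemma}\label{proper}
The function $F$ is smooth, proper and bounded from below on $\Delta\backslash X$.
\end{lemma}

\begin{proof}
Choose $s'$ with $\delta_u(\Delta)<s'<s$. There is a constant $C$ such that $N(x,R)\le Ce^{s'R}$ for all $x$ and all $R\ge0$. Summing over shells of width one gives
\[
\sum_{g\in\Delta}e^{-s\,b(x,g\cdot o)}\le C'e^{-(s-s')\,d(x,\Delta\cdot o)}.
\]
The series converges locally uniformly, and so do its derivatives, by the observation after Lemma \ref{kernel}. The displayed bound gives the other two assertions.
\end{proof}

The second lemma is the heart of the argument.

\begin{lemma}\label{index}
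Let $x\in X$. If $\Hess F$ is nonpositive on a subspace $\mathcal A\subset T_xX$ of dimension $k$, then $k\le p(1+s)$.
\end{lemma}

\begin{proof}
We move $x$ to $o$ by an isometry and identify $T_xX$ with $\R^{q\times p}$. Let $\sigma_g$ be the matrix attached by Lemma \ref{kernel} to the image of $g\cdot o$. Let $(w_g)$ be the probability vector proportional to $e^{-s\,b(x,g\cdot o)}$, and define two quadratic forms by
\[
\mathcal C(a)=\sum_g w_g\,\ell_{\sigma_g}(a)^2,\qquad \mathcal H(a)=\sum_g w_g\,h_{\sigma_g}(a).
\]
Differentiating twice, we find
\[
\Hess F(a,a)=\mathcal H(a)-s\,\mathcal C(a)+s\,dF(a)^2.
\]
Hence $\mathcal H\le s\,\mathcal C$ on $\mathcal A$. Since $\mathcal H$ is positive definite, $\mathcal C$ is positive definite on $\mathcal A$. Choose a $\mathcal C$-orthonormal basis $a_1,\dots,a_k$ of $\mathcal A$. The functions $g\mapsto\ell_{\sigma_g}(a_i)$ are then orthonormal in $\ell^2(\Delta,w)$. Put
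\[
\tau_i=\sum_g w_g\,\ell_{\sigma_g}(a_i)\,\sigma_g\in\R^{q\times p}.
\]

We now use the operators $D_a:\mathcal S\to\mathcal S\otimes\R^p$ of Appendix \ref{fermion}, where $\mathcal S=\wedge\R^q$. Traces and Hilbert--Schmidt norms are normalized as in that appendix. Consider the endomorphism of $\mathcal S\otimes\R^k$ with blocks
\[
\mathbf Z_{ij}=D_{\tau_i}^*D_{a_j}=\sum_g w_g\,\ell_{\sigma_g}(a_i)\,D_{\sigma_g}^*D_{a_j}.
\]
It factors through $\mathcal S\otimes\R^p$, so its rank is at most $2^qp$. By Lemma \ref{clifford},
\[
\mathbf{Tr}\,\mathbf Z=\sum_{i=1}^k\sum_g w_g\,\ell_{\sigma_g}(a_i)^2=k.
\]
For each $j$, Bessel's inequality and the same lemma give
\[
\sum_{i=1}^k\|\mathbf Z_{ij}\|_2^2\le\sum_g w_g\,\|D_{\sigma_g}^*D_{a_j}\|_2^2\le\mathcal C(a_j)+\mathcal H(a_j)\le1+s.
\]
Thus $\|\mathbf Z\|_2^2\le k(1+s)$. The rank inequality \eqref{rankineq} now reads $k^2\le p\,k(1+s)$.
\end{proof}

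\begin{proof}[Proof of Theorem \ref{dimension}]
By Lemma \ref{index}, at every point the Hessian of $F$ has at most $p(1+s)$ nonpositive eigenvalues. This condition is open in the strong $C^2$ topology. So is the condition of being proper and bounded from below. Hence $\Delta\backslash X$ carries a proper Morse function, bounded from below, all of whose critical points have index at most $p(1+s)$. By \cite[Theorem 3.5]{Milnor}, it has the homotopy type of a CW complex of dimension at most $p(1+s)$. It remains to take $s$ so close to $\delta_u(\Delta)$ that $p(1+s)$ and $p(1+\delta_u(\Delta))$ have the same integer part, and to recall \eqref{twice}.
\end{proof}

\begin{example}[Equality in the first bound]
Let $k\ge2$, and let $\Delta$ be a torsion-free cocompact lattice in $SO_0(1,k)^p\subset O(p,kp)$. It acts on $Y=(\mathbb H^k)^p\subset X$, which is the fixed point set of the group $\{\pm1\}^p$ of block signs. For $x\in X$, the center of mass $\bar x$ of the orbit of $x$ under this finite group lies in $Y$. By convexity, $b(\bar x,y)\le b(x,y)$ for all $y\in Y$. So $\delta_u$ can be computed with centers in $Y$. There $d$ is the sum of the $p$ hyperbolic distances, and $\delta_u=k-1$. Therefore $\cd\Delta=kp=p(1+\delta_u)$.
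\end{example}

\begin{example}[The factor $2$]
Let $\mathcal O$ be the ring of integers of a totally real field of degree $p$, and $\mathcal U$ its group of totally positive units. The group $\Delta=\mathcal O^k\rtimes\mathcal U$ acts on $(\mathbb H^{k+1})^p$ by similarities of the upper half-spaces, and
\[
J(v,u)\asymp\prod_{i=1}^p(1+u_i^2+|v_i|^2).
\]
The sum of $J^{-s}$ over $v$ converges exactly when $s>k/2$. It is then comparable to $\prod_i(1+u_i^2)^{k/2-s}$, which is summable over $\mathcal U$. Thus $\delta=k/2$ and
\[
\cd\Delta=kp+p-1=p(1+2\delta)-1.
\]
Letting $k\to\infty$, we see that the factor $2$ cannot be lowered for any $p$.
\end{example}

\section{Growth of proper affine actions}

We return to the group $\Gamma$ and to the notation of section \ref{linearpart}. Our aim is the following estimate.

\begin{proposition}\label{growth}
The group $\Delta$ of Proposition \ref{structure} satisfies $\delta(\Delta)\le1$.
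\end{proposition}

We argue by contradiction, and assume in the next three lemmas that $\delta(\Delta)>1$. Let $h=u\,\mathrm{diag}(s_1,\dots,s_n)\,u'$ be a singular value decomposition. When $s_j>s_{j+1}$, we write
\[
E_j(h)=u\spn(e_1,\dots,e_j),\qquad E_j'(h)=u'^{-1}\spn(e_{j+1},\dots,e_n).
\]
The first step is to select large alphabets $A_\nu$ whose letters look alike. Constants, including those implied by $\asymp$, do not depend on $\nu$ unless we say so.

\begin{lemma}\label{alphabet}
There are $s>1$, finite sets $A_\nu\subset\Gamma$, and numbers $\lambda_1\ge\dots\ge\lambda_n>0$ depending on $\nu$, with product $1$, such that:
\begin{enumerate}[\rm (a)]
\item The number $J_\nu=\prod_i\max(1,\lambda_i)$ tends to infinity, and $\#A_\nu\ge J_\nu^s$.
\item For $\gamma\in A_\nu$ we have $s_i(\rho(\gamma))\asymp\lambda_i$. Each of the sequences $\lambda_i$ and $\lambda_i/\lambda_{i+1}$ is bounded above or tends to infinity.
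\item For every compact $\mathcal K\subset GL_n(\R)$, the number of $\gamma\in A_\nu$ with $\rho(\gamma)\in h\mathcal K$ is bounded independently of $\nu$ and of $h\in GL_n(\R)$.
\item Let $I$ be the set of $j$ such that $\lambda_j/\lambda_{j+1}\to\infty$. For $j\in I$, the spaces $E_j(\rho(\gamma))$ and $E_j'(\rho(\gamma))$ converge, uniformly in $\gamma\in A_\nu$, to spaces $E_j$ and $E_j'$ with $E_j\oplus E_j'=\R^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $1<s<s'<\delta(\Delta)$. By Proposition \ref{structure}(b), there are $R_\nu\to\infty$ such that at least $R_\nu^{s'}$ of the elements $\gamma_g$ satisfy $R_\nu\le J(\rho(\gamma_g))\le2R_\nu$. The singular values of these matrices $h=\rho(\gamma_g)$ lie between $1/(2R_\nu)$ and $2R_\nu$. We sort the matrices according to the dyadic intervals containing their singular values, and according to the values of $\wedge^jh/\|\wedge^jh\|$, $1\le j<n$, up to an error $1/\log R_\nu$. The number of classes is at most a power of $\log R_\nu$. Let $A_\nu$ be a largest class, and let the $\lambda_i$ be the singular values of one of its members. Along a subsequence, (a) and (b) hold, and $\wedge^jh/\|\wedge^jh\|$ converges uniformly on $A_\nu$ to an operator $\pi_j$. Property (c) holds because $\Delta$ is discrete and $Z$ is compact.

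For $j\in I$ the operator $\pi_j$ has rank one, and the spaces in (d) converge. Their limits are complementary if and only if $\pi_j^2\ne0$. To achieve this, decompose $\wedge^j\R^n$ into irreducible $H$-modules. The operator $\pi_j$ preserves each summand. Having rank one, it vanishes on all summands but one. By irreducibility of that summand, $f\mapsto\pi_j(\wedge^jf)\pi_j$ is not identically zero on $H$. Since $H$ is connected and $\rho(\Gamma)$ is Zariski dense, a single $f=\rho(\gamma_0)$ makes these operators non-zero for all $j\in I$. Replace $A_\nu$ by $A_\nu\gamma_0$. This preserves (a), (b), (c), and replaces $\pi_j$ by a multiple of $\pi_j\circ\wedge^jf$, whose square is non-zero.
\end{proof}

Next, words in these alphabets represent many different elements.

\begin{lemma}\label{words}
There is a constant $C_1$ such that, for all large $\nu$ and all $N\ge1$, an element of $\Gamma$ is represented by at most $C_1^N$ words of length $N$ in $A_\nu$.
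\end{lemma}

\begin{proof}
Let $\mathcal N$ be a compact neighborhood of the partial flag $\xi=(E_j)_{j\in I}$ such that $\xi_j'\cap E_j'=0$ for all $\xi'\in\mathcal N$ and $j\in I$. Put $\xi_n'=\R^n$. By (b) and (d), for large $\nu$ every $h\in\rho(A_\nu)$ maps $\mathcal N$ into itself and satisfies
\begin{equation}\label{expand}
|hv|\ge c\,\lambda_j|v|,\qquad v\in\xi_j',\quad \xi'\in\mathcal N,\quad j\in I\cup\{n\}.
\end{equation}

Let $\gamma$ be given. Choose $w\in O(n)$ carrying the standard flag of type $I$ to $\rho(\gamma)\xi$. Suppose that $\gamma=\gamma_N\cdots\gamma_1$ with letters in $A_\nu$, and let $h=\rho(\gamma_N)$. The flag $\xi'=h^{-1}\rho(\gamma)\xi$ lies in $\mathcal N$. For $1\le i\le n$, let $j$ be the least element of $I\cup\{n\}$ with $j\ge i$. Then $\lambda_i\asymp\lambda_j$ and $h^{-1}we_i\in\xi_j'$, so \eqref{expand} gives $|h^{-1}we_i|\le C/\lambda_i$.

With $D=\mathrm{diag}(\lambda_1,\dots,\lambda_n)$, the matrix $h^{-1}wD$ thus has bounded norm and determinant $\pm1$. Hence $h\in wD\mathcal K$ for a fixed compact set $\mathcal K$. By (c), there are at most $C_1$ possibilities for $\gamma_N$. We conclude by induction on $N$.
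\end{proof}

Finally, each word carries a definite volume from a fixed ball into a ball of controlled size. We write $B_R$ for the Euclidean ball of radius $R$ about the origin.

\begin{lemma}\label{volume}
There are constants $c,C_2,C_3>0$ with the following property. For each large $\nu$, after a linear conjugation of the action, there is a radius $R$, depending on $\nu$, such that every word $\gamma$ of length $N\ge1$ in $A_\nu$ satisfies
\[
\vol\big(\gamma B_R\cap B_{RC_3^N}\big)\ge c\,(C_2J_\nu)^{-N}.
\]
\end{lemma}

\begin{proof}
Let $m$ be the number of indices $i$ with $\lambda_i\to\infty$. Then $0<m<n$, the sequence $\lambda_{m+1}$ is bounded, and $m\in I$. For $h\in\rho(A_\nu)$, let $\Pi_h$ and $\Pi_h'$ be the orthogonal projections with kernels $E_m(h)$ and $E_m'(h)$. They satisfy
\begin{equation}\label{projections}
|\Pi_h\,hz|\le s_{m+1}(h)\,|z|,\qquad |\Pi_h'z|\le s_m(h)^{-1}|hz|.
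\end{equation}
Let $\Pi$ and $\Pi'$ be their limits. By (d), there is $C_0\ge1$ such that, for large $\nu$,
\begin{equation}\label{transverse}
|z|\le C_0\big(|\Pi_hz|+|\Pi_{h'}'z|\big),\qquad h,h'\in\rho(A_\nu),
\end{equation}
and the same holds with either projection replaced by its limit. Choose a constant $\Lambda\ge1+s_{m+1}(h)$ valid for all letters, and put $C_3=4C_0\Lambda$. Let $\ve$ be the maximum of $s_m(h)^{-1}$ over $\rho(A_\nu)$. We take $\nu$ so large that $C_0\,\ve\,(C_3+1)\le\frac14$.

By Remark \ref{rescale}, we conjugate the action so that $\|L(\gamma)-\rho(\gamma)\|\le1$ on $A_\nu$. The singular values of $L(\gamma)$ and $\rho(\gamma)$ then differ by at most $1$, so $J(L(\gamma))\le C_2J_\nu$ on $A_\nu$. Let $v$ be the largest norm of the translation part of a letter. This number may depend on $\nu$.

Let $\gamma=\gamma_N\cdots\gamma_1$ and $h_j=\rho(\gamma_j)$. Consider a trajectory $z_j=\gamma_jz_{j-1}$ such that $|\Pi z_0|\le r$ and $|\Pi'z_N|\le r$. Since $|z_j-h_jz_{j-1}|\le|z_{j-1}|+v$, the inequalities \eqref{projections} give
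\[
|\Pi_{h_j}z_j|\le\Lambda|z_{j-1}|+v,\qquad
|\Pi_{h_{j+1}}'z_j|\le\ve\big(|z_{j+1}|+|z_j|+v\big).
\]
Insert these bounds in \eqref{transverse}, using the two boundary conditions for $j=0$ and $j=N$. For $\mu=\max_jC_3^{-j}|z_j|$ we obtain
\[
\mu\le C_0\Big(\frac{\Lambda}{C_3}+\ve(C_3+1)\Big)\mu+C_0(2v+r)\le\frac\mu2+C_0(2v+r).
\]
Therefore
\begin{equation}\label{apriori}
|z_j|\le2C_0(2v+r)\,C_3^j,\qquad 0\le j\le N.
\end{equation}

The same estimate applies to the linear parts of the letters, with $v=r=0$. It shows that the linear map $z\mapsto(\Pi z,\Pi'L(\gamma)z)$ from $\R^n$ to $E_m^\perp\oplus E_m'^\perp$ is injective, hence bijective. This map is block triangular for $\R^n=E_m^\perp\oplus E_m$. Its determinant is thus that of $\Pi'L(\gamma)|_{E_m}$, whose absolute value is at most $J(L(\gamma))\le(C_2J_\nu)^N$. Consequently the set
\[
\Omega=\{z\in\R^n:\ |\Pi z|\le1,\ |\Pi'\gamma z|\le1\}
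\]
has volume at least $c\,(C_2J_\nu)^{-N}$. Put $R=2C_0(2v+1)$. By \eqref{apriori}, $\Omega\subset B_R$ and $\gamma\Omega\subset B_{RC_3^N}$. Since $\gamma$ preserves volume, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{growth}]
Fix a large $\nu$. The action is properly discontinuous, so there is a number $Q$, depending on $\nu$, such that no point lies in more than $Q$ of the sets $\gamma B_R$, $\gamma\in\Gamma$. By Lemma \ref{words}, words of length $N$ represent at least $(\#A_\nu/C_1)^N$ distinct elements. Lemma \ref{volume} then gives
\[
c\,\Big(\frac{\#A_\nu}{C_1C_2J_\nu}\Big)^N\le Q\,\vol(B_R)\,C_3^{nN}.
\]
Taking $N$-th roots and letting $N\to\infty$, we find $J_\nu^s\le\#A_\nu\le C_1C_2C_3^nJ_\nu$. The constants do not depend on $\nu$, while $s>1$ and $J_\nu\to\infty$. This is a contradiction.
\end{proof}

Together, Theorem \ref{dimension} and Propositions \ref{structure} and \ref{growth} give the first part of Theorem \ref{main-intro}.

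\begin{theorem}
Let $\Gamma\subset O(p,q)\ltimes\R^{p+q}$ be finitely generated and act properly discontinuously. Then a subgroup $\Gamma'$ of finite index has a polycyclic normal subgroup $K$ such that $\Delta=\Gamma'/K$ has a classifying space of dimension at most $3p$.
\end{theorem}

The statements about compact quotients are now immediate.

\begin{corollary}
If $M=\Gamma\backslash\R^{p+q}$ is compact, the Hirsch length of $K$ is at least $q-2p$. If in addition $q>2p$ and $\Gamma$ is torsion-free, the simplicial volume and the $L^2$-Betti numbers of $M$ vanish.
\end{corollary}

\begin{proof}
We may assume that $\Gamma'$ is torsion-free. Then $\cd K$ is the Hirsch length of $K$, and
\[
p+q=\cd\Gamma'\le\cd K+\cd\Delta\le\cd K+3p.
\]
Suppose that $q>2p$. Both invariants are multiplicative under finite covers, so it is enough to treat $M'=\Gamma'\backslash\R^n$. A group with an infinite amenable normal subgroup has vanishing $L^2$-Betti numbers \cite{CG}. This applies to $\Gamma'$, and $M'$ is aspherical. By Gromov's mapping theorem \cite{Gromov}, an epimorphism with amenable kernel preserves the $\ell^1$-seminorm on real homology. So the simplicial volume of $M'$ is the seminorm of a class in $H_n(\Delta;\R)$. This space is zero, since $n>3p$.
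\end{proof}

\appendix

\section{Appendices}

\subsection{Fermion calculus}\label{fermion}

We refer to \cite[Chapter I]{LM} for Clifford algebras. Let $\mathcal S=\wedge\R^q$, and for $v\in\R^q$ let $c(v)=v\wedge{}+\iota_v$. These operators are symmetric and satisfy
\[
c(v)c(w)+c(w)c(v)=2\langle v,w\rangle.
\]
For an endomorphism $\mathbf Z$ of $\mathcal S\otimes\R^k$, $k\ge1$, we use the normalizations
\[
\mathbf{Tr}\,\mathbf Z=2^{-q}\tr\mathbf Z,\qquad \|\mathbf Z\|_2^2=\mathbf{Tr}(\mathbf Z^*\mathbf Z).
\]
Write $c_\alpha=c(e_\alpha)$. The identity and the products $c_\alpha c_\beta$, $\alpha<\beta$, are orthonormal for $\|\cdot\|_2$. To a matrix $a\in\R^{q\times p}$ we attach the operator
\[
D_a:\mathcal S\to\mathcal S\otimes\R^p,\qquad D_a\psi=\sum_{r=1}^pc(ae_r)\psi\otimes e_r,
\]
which depends linearly on $a$.

\begin{lemma}\label{clifford}
Let $\sigma,a\in\R^{q\times p}$ with $\|\sigma\|\le1$. In the notation of Lemma \ref{kernel},
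\[
\mathbf{Tr}(D_\sigma^*D_a)=\ell_\sigma(a),\qquad \|D_\sigma^*D_a\|_2^2\le\ell_\sigma(a)^2+h_\sigma(a).
\]
\end{lemma}

\begin{proof}
Let $W=\sigma a^T\in\R^{q\times q}$. Then
\[
D_\sigma^*D_a=\sum_{r=1}^pc(\sigma e_r)c(ae_r)=\sum_{\alpha,\beta}W_{\alpha\beta}\,c_\alpha c_\beta
=\tr W+\sum_{\alpha<\beta}(W_{\alpha\beta}-W_{\beta\alpha})\,c_\alpha c_\beta.
\]
The normalized trace is therefore $\tr W=\ell_\sigma(a)$, and the squared norm is
\[
(\tr W)^2+|W|^2-\tr(W^2).
\]
It remains to note that $|W|\le|a|$ and $\tr(W^2)=\tr((\sigma^Ta)^2)$.
\end{proof}

\subsection{The rank inequality}

The absolute value of the trace of a matrix is at most the sum of its singular values. By the Cauchy--Schwarz inequality, $(\tr\mathbf Z)^2\le\rank(\mathbf Z)\tr(\mathbf Z^*\mathbf Z)$. With the normalizations above, this becomes
\begin{equation}\label{rankineq}
(\mathbf{Tr}\,\mathbf Z)^2\le2^{-q}\rank(\mathbf Z)\,\|\mathbf Z\|_2^2.
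\end{equation}

\end{document}
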